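# Second-order Tracy–Widom asymptotics at every regular edge of real covariance and MANOVA matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fan and Johnstone proved that the extreme eigenvalue of $X^\top TX$ at any regular spectral edge has a Tracy–Widom limit, for $T$ of arbitrary signature. Under the same hypotheses we prove convergence at rate $N^{-2/3+\varepsilon}$ in Kolmogorov distance, after an explicit $O(1/N)$ correction of the centering. The entries of $X$ may be discrete, skewed and non-identically distributed. We also identify the leading error, of order $N^{-1/3}$, of the uncorrected approximation.

## 1. Introduction

### 1.1 Setting

We use the hypotheses of [FJ]. Let $H=X^\top TX$, where $T=\operatorname{diag}(t_1,\dots,t_M)$ is real with $|t_\alpha|\le C$. The real $M\times N$ matrix $X$ has independent entries, and
$$C^{-1}\le M/N\le C,\qquad \mathbb EX_{\alpha i}=0,\qquad \mathbb EX_{\alpha i}^2=1/N,\qquad \mathbb E|\sqrt NX_{\alpha i}|^p\le C_p\ \text{ for all }p .$$
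Put
$$z_0(w)=-\frac1w+\frac1N\sum_\alpha\frac{t_\alpha}{1+t_\alpha w}.$$
The deterministic approximation to the spectrum of $H$ has Stieltjes transform $m_0$, where $z_0(m_0(z))=z$. Its soft edges are the values $E=z_0(m)$ at the real nondegenerate critical points $m$ of $z_0$ [FJ, Prop. 2.1].

Write $a_k=z_0^{(k)}(m)/k!$. The edge is a right edge if $a_2>0$ and a left edge if $a_2<0$. It is *$\tau$-regular* if
$$|m|<\tau^{-1},\qquad |a_2|>\tau^2,\qquad |m+t_\alpha^{-1}|>\tau\ \text{ whenever }t_\alpha\neq0 .$$

For a small constant $\delta>0$, let $\lambda$ be the largest (right edge) or smallest (left edge) eigenvalue of $H$ in $[E-\delta,E+\delta]$. Let $\sigma=a_2^{1/3}N^{-2/3}$, with the real cube root, so that $\sigma<0$ at a left edge. Let $F_1$ be the GOE Tracy–Widom distribution function.

### 1.2 Previous results

- Fan and Johnstone [FJ, Thm 2.9] proved $\mathbb P((\lambda-E)/\sigma\le x)\to F_1(x)$ at every regular edge, without a rate. They built on Lee and Schnelli [LS].
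- For $T=I$ and Gaussian $X$, Ma [Ma] obtained the rate $N^{-2/3}$ from exact formulas, after replacing $M,N$ by $M-\frac12,N-\frac12$ in the normalization.
- For $T=I$ and general entries, Wang [Wa] obtained $N^{-2/9+\varepsilon}$ for the largest eigenvalue. Schnelli and Xu [SX] improved this to $N^{-1/3+\varepsilon}$, which is the best non-Gaussian rate I know of. Wang also obtained a slower polynomial rate for the largest eigenvalue when $T>0$ is diagonal.
- Other work enlarges the class of models for which the limit holds: non-diagonal $T\geq0$ [KY], weaker moment assumptions [DY], and dependent coordinates [CL].

### 1.3 The new result

Let $\kappa_{\alpha i}=N^2\mathbb EX_{\alpha i}^4-3$, and define
$$c_G=\frac1m+\frac{a_3}{2a_2},\qquad c_\kappa=-\frac m{N^2}\sum_{\alpha,i}\frac{\kappa_{\alpha i}\,t_\alpha^2}{(1+t_\alpha m)^3}.$$

**Theorem 1.** Let $E$ be a $\tau$-regular edge. There is $\delta>0$ such that, for every $\varepsilon>0$ and all $N\ge N_0(\varepsilon)$,
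$$\sup_{x\in\mathbb R}\left|\mathbb P\left(\frac{\lambda-E-(c_G+c_\kappa)/N}{\sigma}\le x\right)-F_1(x)\right|\le N^{-2/3+\varepsilon}.$$
Here $\delta$ and $N_0(\varepsilon)$ depend on the model only through $\tau$ and the constants in §1.1.

**Corollary 2.** Uniformly in $x$,
$$\mathbb P\left(\frac{\lambda-E}\sigma\le x\right)=F_1(x)-\frac{c_G+c_\kappa}{a_2^{1/3}N^{1/3}}F_1'(x)+O(N^{-2/3+\varepsilon}).$$
For Gaussian $X$, the coefficient of $F_1'$ is positive and of exact order $N^{-1/3}$ at every regular edge.

*Proof.* The expansion is Taylor's formula. For Gaussian $X$ we have $c_\kappa=0$. Using $a_1=0$ and (2.1) below,
$$c_G=-\frac1{2m^2a_2}\cdot\frac1N\sum_\alpha\frac{t_\alpha^2}{(1+t_\alpha m)^4}.$$
The last average is of order one by (I1) below and $a_1=0$. ∎

This explains the conservative bias seen in the simulations of [FJ] and shows how to remove it. For the largest eigenvalue with $T=I$,
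$$c_G+c_\kappa=(\bar\kappa-\tfrac12)\,(\sqrt M+\sqrt N)^2/\sqrt{MN},$$
where $\bar\kappa$ is the average of the $\kappa_{\alpha i}$. For $\bar\kappa=0$ this recovers Ma's centering. It also shows that the exponent $1/3$ in [SX] is sharp for the centering used there, as those authors suspected, whenever $\bar\kappa$ stays away from $\frac12$.

To my knowledge, Theorem 1 is new both for $T=I$ with non-Gaussian entries and for real Gaussian entries with general $T$. For Gaussian $X$, rotation invariance extends it to non-diagonal symmetric $T$, and hence to the MANOVA null models of [FJ]. I do not claim that the exponent $2/3$ is best possible for every model.

### 1.4 Method

Section 3 replaces the indicator of $\{\lambda\le \cdot\}$, for Gaussian $X$, by an observable that is smooth on nearly the Tracy–Widom scale. It uses a Gaussian change of variables of Ramer type [Ra] and an argument of Minami [Mi].

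Section 4 compares such observables along paths of matrices $T$. The cancellations are higher-order forms of the "optical theorems" of [LS, FJ]. We derive them from the Stein–Haff identity [Ha], written with a Dunkl-type operator; see [KX, BH] for related uses of Dunkl operators and loop equations. Sending one $t_\alpha$ to infinity changes $N$ to $N-1$. The rate then follows by telescoping, without exact formulas.

Section 5 treats general entries. It uses the mixture interpolation of [KY], and ideas of iterated comparison and unmatched indices from [SX]. A conditional central limit theorem, in the spirit of [Ch], removes the smoothing error of order $N^{-1/3}$. Fourth-cumulant edge shifts are familiar for sparse matrices [HLS].

## 2. Preliminaries

Replacing $T$ by $-T$ changes the signs of $E,m,\sigma,c_G,c_\kappa$. We therefore consider only right edges.

Fix a small $\varepsilon>0$ and put
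$$h=N^{-1/3},\qquad r=N^\varepsilon .$$
Any $r$ within a factor $2$ of $N^\varepsilon$ works equally well. Constants $c,C$ may depend on $\varepsilon$. We write $A\lesssim B$ or $A=\tilde O(B)$ if $|A|\le Cr^{C_0}B$ with $C_0$ **independent of $\varepsilon$**. It suffices to prove Theorem 1 with error $\tilde O(h^2)$.

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. The quantities we integrate have polynomially bounded moments, so such complements contribute $O(N^{-D})$. We usually omit these terms.

Set $b_\alpha=t_\alpha/(1+t_\alpha m)$. Since $t_\alpha/(1+t_\alpha w)=b_\alpha/(1+b_\alpha(w-m))$,
$$a_k=(-1)^k\Big(\frac1N\sum_\alpha b_\alpha^{k+1}-m^{-k-1}\Big).\tag{2.1}$$
Let $(\lambda_j,u_j)$ be orthonormal eigenpairs of $H$, and let $v_j=(u_j,TXu_j)\in\mathbb R^{N+M}$. Put $m_N(z)=N^{-1}\operatorname{Tr}(H-z)^{-1}$ and
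$$G(z)=\begin{pmatrix}-z&X^\top\\X&-T^{-1}\end{pmatrix}^{-1}=\sum_j\frac{v_jv_j^\top}{\lambda_j-z}-\begin{pmatrix}0&0\\0&T\end{pmatrix}.\tag{2.2}$$
The last expression defines $G$ when $T$ is singular.

We use the following results of [FJ], valid at a regular right edge for small $\delta$.

**(I1)** [Prop. 3.1] $|m|$, $a_2$ and $|1+t_\alpha m|$ are of order one, and $|E|\le C$.

**(I2)** [Prop. 3.3, Thm 3.5] Let $z=y+i\eta$ with $|y-E|\le\delta$ and $N^{-9/10}\le\eta\le1$. Then $|m_0-m|\le C|z-E|^{1/2}$, and $\operatorname{Im}m_0\asymp|z-E|^{1/2}$ if $y\le E$. For every $\varepsilon'>0$, w.o.p.,
$$|m_N-m_0|\le \frac{N^{\varepsilon'}}{N\eta},\qquad \big\|G-\operatorname{diag}\big(m_0I,-T(1+m_0T)^{-1}\big)\big\|_{\max}\le N^{\varepsilon'}\Big(\sqrt{\frac{\operatorname{Im}m_0}{N\eta}}+\frac1{N\eta}\Big).$$

**(I3)** [Thm 2.8] For every $\varepsilon'>0$, w.o.p. $H$ has no eigenvalue in $[E+N^{-2/3+\varepsilon'},E+3\delta]$.

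We also use the qualitative limit [FJ, Thm 2.9], but only for Gaussian $X$ and scalar $T$.

**Stability.** Suppose the $b_\alpha$, computed with the same $m$, are changed but stay bounded, and that $\vartheta=N^{-1}\sum|\Delta b_\alpha|$ is small. Then $z_0$ changes by $O(\vartheta)$ on a fixed complex neighbourhood of $m$. If the new $T$ is bounded, it therefore has a regular right edge, with uniform constants. The numbers $m,a_2,a_3$ change by $O(\vartheta)$, and
$$\Delta E=N^{-1}\sum_\alpha\Delta b_\alpha+O(\vartheta^2).\tag{2.3}$$

Put $\mu=E+c_G/N$ and $\hat H=(H-\mu)/\sigma$, with eigenvalues $\hat\lambda_j$. Let $\zeta_1\ge\zeta_2$ be the two largest eigenvalues of $\hat H$ in $[-\delta/\sigma,\delta/\sigma]$; a missing one is set to $-\delta/\sigma$. Write
$$\zeta=(\zeta_1,\zeta_2),\qquad \gamma=\zeta_1-\zeta_2,\qquad \Pi=\operatorname{diag}(mI,-b_1,\dots,-b_M).$$

**Lemma 3.** The following hold w.o.p.

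(a) $-r\le\zeta_2\le\zeta_1\le r$, and $\hat H$ has no eigenvalue in $(r,2\delta/\sigma]$.

(b) $\|(\hat H-i)^{-1}\|_{HS}^2\le r$ and $\|G(\mu+i\sigma)-\Pi\|_{\max}\le rh$.

(c) $\|X\|\le C$ and $\|L(X)\|\le C$. Here $L$ is a rational matrix function, defined in the proof, which satisfies
$$X^\top TL=I+a(H-E)\tag{2.4}$$
for a bounded constant $a$.

*Proof.* Part (b) follows from (I2), and the upper bounds in (a) follow from (I3).

For the lower bound in (a), take $\eta=h^2$ and $y=E-r\eta/2$. By (I2),
$$\sum_j\frac{\eta^2}{(\lambda_j-y)^2+\eta^2}\ge c\sqrt r .$$
Eigenvalues outside $[E-r\eta,E]$ contribute at most $C\eta^2\sum_j|\lambda_j-E-ir\eta|^{-2}\le Cr^{-1/2}$, again by (I2). So this interval contains at least two eigenvalues. As $\varepsilon$ is arbitrary, (a) follows.

The bound on $\|X\|$ is standard. Let $T_1=T-c_0T^2$ with $c_0$ a small constant. By (2.3), its edge is $E-c_0m^{-2}+O(c_0^2)$. By (I3) for $T_1$, w.o.p. $E$ is at distance at least $2c_1$ from the spectrum of $X^\top T_1X$, for a constant $c_1>0$.

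If $|E|\le c_1$, take $L=(I-c_0T)X(X^\top T_1X)^{-1}$ and $a=0$. Otherwise take $L=X/E$ and $a=1/E$. ∎

## 3. Smoothing in the Gaussian model

In §§3–4, $X$ is Gaussian.

Let $g(y)=g_0(y/r)$, where $g_0:\mathbb R\to[0,1]$ is smooth, equals $1$ on $[-6,6]$, and is supported in $(-7,7)$. Let $W$ be either $I$ or an independent GOE matrix with off-diagonal variance $1$. Define
$$A_s=\hat H+s\,g(\hat H)Wg(\hat H),\qquad s_0=r^{-10}.$$
Define $\zeta^s$ from $A_s$ as $\zeta$ was defined from $\hat H$.

**Lemma 4.** There are random variables $R_s$, holomorphic in $|s|<s_0$, with $\mathbb E|R_s|^2\le C$ and $R_0=1$ w.o.p. For each real $s$, we have $R_s\in[\frac12,2]$ w.o.p., and there is a random vector $e_s$ with $|e_s|\le Ch^2$ such that
$$\mathbb P(\zeta^s\in \mathcal S)=\mathbb E[R_s;\ \zeta+e_s\in \mathcal S]+O(N^{-D})\tag{3.1}$$
for all Borel sets $\mathcal S\subset\mathbb R^2$.

*Proof.* We construct a map of $X$ that approximately undoes the perturbation, and then change variables.

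Let $\hat G=(\hat H-i)^{-1}$. By Lemma 3(b), w.o.p. $\|W\|\le N$ and $\|\hat GW\hat G\|_{HS}\le r^2$. Given $W$, let $\Omega_0$ be the set of $X$ satisfying these bounds and Lemma 3. Let $\Omega\subset\Omega'$ be its open Hilbert–Schmidt neighbourhoods of radii $c\sigma$ and $2c\sigma$. For small $c$ and $X\in\Omega'$, the matrix $\hat H(X)$ is within $1/4$ of $\hat H(X_0)$ for some $X_0\in\Omega_0$.

*Step 1: inverting the perturbation.* In the Helffer–Sjöstrand formula for $g$, use an almost analytic extension of high order and discard the region $|\operatorname{Im}w|<1$. This gives
$$\tilde g(y)=\int\frac{d\nu(w)}{y-w},\qquad \operatorname{supp}\nu\subset\{|w|\le Cr,\ |\operatorname{Im}w|\ge1\},\qquad \|\nu\|\le Cr .$$
The function $\tilde g$ is real on $\mathbb R$, and $\sup_{\mathbb R}|\tilde g-g|+|\int d\nu|\le N^{-10}$.

Put $B(K)=\tilde g(K)W\tilde g(K)$ for complex symmetric $K$ with $\|K-\hat H(X_0)\|\le1/2$. For $w\in\operatorname{supp}\nu$ we can write $(K-w)^{-1}=P\hat G=\hat GP^\top$, where $\|P\|\le Cr$ and $\hat G$ is evaluated at $X_0$. Hence
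$$\|(K-w)^{-1}\|_{HS}\le Cr^{3/2},\qquad \|(K-w)^{-1}W(K-w')^{-1}\|_{HS}\le Cr^4 .$$
A linear map $Y\mapsto P_1YP_2$ has Hilbert–Schmidt norm at most $\|P_1\|_{HS}\|P_2\|_{HS}$. Therefore $B(K)$, $KB(K)$ and the differential $dB(K)$ all have Hilbert–Schmidt norm at most $r^8$.

By the contraction principle, for $|s|<s_0$ the equation $K+sB(K)=\hat H$ has a unique solution $K=\hat H+B_s$ near $\hat H$. It is holomorphic in $s$ and real for real $s$. Regarding $B_s$ as a function of $\hat H$, we have $dB_s=-s\,dB\,(1+s\,dB)^{-1}$. Thus
$$\|B_s\|_{HS}+\|\hat HB_s\|_{HS}+\|dB_s\|_{HS}\le Cr^{-2}.$$

*Step 2: lifting to $X$.* Put $U_s(X)=\frac\sigma2LB_s$. The differential $dL[Y]$ is a sum of boundedly many terms $P_1YP_2$ or $P_1Y^\top P_2$ with $\|P_i\|\le C$. Also, $X\mapsto\hat H$ has Lipschitz constant $C/\sigma$. So on $\Omega'$,
$$\|U_s\|_{HS}\le C\sigma r^{-2},\qquad\|dU_s\|_{HS}\le C(1+\sigma\sqrt N)r^{-2}\le Cr^{-2}.$$
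By (2.4), $\hat H(X+U_s)=\hat H+B_s+O(\sigma)$ in Hilbert–Schmidt norm. For real $s$ this gives $\|A_s(X+U_s)-\hat H(X)\|\le C\sigma$. By Weyl's inequality,
$$\zeta^s(X+U_s)=\zeta(X)+O(h^2).\tag{3.2}$$

*Step 3: changing variables.* Let $U$ be any smooth real field on $\Omega'$ with $\|U\|_{HS}\le c\sigma/4$ and $\|dU\|_{HS}\le1/2$. The map $X\mapsto X+U$ is injective on $\Omega$, because two points with the same image are joined by a segment in $\Omega'$. The image of $\Omega$ contains $\Omega_0$, by the contraction principle. The Gaussian change-of-variables weight is
$$R(U)=\det(1+dU)\exp\big(-N\operatorname{Tr}X^\top U-\tfrac N2\operatorname{Tr}U^\top U\big).$$
It satisfies $\mathbb E_X[1_\Omega R(U)]\le1$ and
$$\log R(U)=\Lambda(U)+O(\|dU\|_{HS}^2+N\|U\|_{HS}^2),\qquad \Lambda(U)=\operatorname{Tr}dU-N\operatorname{Tr}X^\top U .$$
This expansion also holds for complex $U$. For real $U$ it gives $\mathbb E_X[1_\Omega e^{\Lambda(U)}]\le C$.

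Apply this bound to $\pm2r\operatorname{Re}U_s$ and $\pm2r\operatorname{Im}U_s$. Since $\Lambda$ is linear, we obtain
$$\mathbb E\big[1_\Omega\exp(r|\log R(U_s)|)\big]\le C .$$
So $R_s=1_\Omega R(U_s)$ satisfies the stated bounds. Equation (3.1) follows from (3.2) and the change of variables. ∎

**Lemma 5.** For $u\ge h^2$ and any interval $I$ with $|I|\ge h^2$,
$$\mathbb P(\zeta_1\in I,\ \gamma\le u)\lesssim|I|\,u,\qquad \mathbb P(\zeta_1\in I)\lesssim|I| .$$

*Proof.* By Lemma 4, $\mathbb P(\zeta\in \mathcal S)\le2\,\mathbb P(\operatorname{dist}(\zeta^s,\mathcal S)\le Ch^2)$. For $W=I$ we have $\zeta^s=\zeta+(s,s)$ w.o.p. Averaging over $s\in[0,s_0/2]$ gives
$$\mathbb P(\zeta_1\in I,\gamma\le u)\lesssim|I|\,\mathbb P(\gamma\le Cu).$$
It remains to show $\mathbb P(\zeta_1^s-\zeta_2^s\le u)\lesssim u$ when $W$ is GOE and $s=s_0/2$.

Condition on $X$. Restrict $A_s$ to the spectral subspace of $\hat H$ for $(-\infty,r]$, and work in an eigenbasis of $\hat H$. There are at most $Cr^3$ indices with $|\hat\lambda_j|\le6r$. W.o.p. $\|A_s-\hat H\|\le1$, and then the top unit eigenvector $\mathbf e$ has at least half its mass on these indices.

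For such an index $j$, let $\omega_j$ be the top eigenvalue of the minor with $j$ removed. It is independent of $W_{jj}$ and lies in $[\zeta_2^s,\zeta_1^s]$. Since $\partial\zeta_1^s/\partial W_{jj}=s\,\mathbf e(j)^2$, integrating over $W_{jj}$ gives
$$\mathbb E[\mathbf e(j)^2;\ \zeta_1^s-\omega_j\le u]\le Cu/s .$$
Summing over $j$ proves the first bound. The second is the case $u=2r$. ∎

**Lemma 6.** For $|x|\le r$ there is a smooth symmetric function $\Phi$ of finite point configurations, depending only on $x,r,\varepsilon$, with the following properties.

(a) Deleting points outside $(-7r,7r)$ does not change $\Phi$.

(b) If $n$ points lie in $[-8r,8r]$, the derivatives of $\Phi$ of order $k$ are $O((n+r)^{C_k})$, with $C_k$ independent of $\varepsilon$.

(c) In every Gaussian model with a regular right edge, $\mathbb P(\zeta_1\le x)=\mathbb E\Phi(\operatorname{spec}\hat H)+\tilde O(h^2)$.

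*Proof.* Choose a smooth function $p$ with bounded derivatives such that $p(y)=y-x$ for $y\le2r$ and $p(y)=-r$ for $y\ge4r$. Choose a smooth $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For a configuration $(y_j)$, put $\mathsf g=\operatorname{diag}g(y_j)$ and $\mathsf p=\operatorname{diag}p(y_j)$. With $W$ a GOE matrix of matching size, define
$$\Phi_s=\mathbb E_W\big[\chi(s^2\|\mathsf gW\mathsf g\|_{HS}^2)\,1\{\mathsf p+s\,\mathsf gW\mathsf g\le0\}\big].$$
Property (a) is clear for $\Phi_s$.

To prove (b) for $s\ge r^{-11}$, split the indices, near a given configuration, into block 1 ($|y_j|\le5r$) and block 2 ($5r<|y_j|\le8r$). Write $A=\mathsf p+s\mathsf gW\mathsf g$. On the support of $\chi$ we have $A_{22}\le-1$. So $A\le0$ is equivalent to
$$W_{11}+\Xi\le0,\qquad \Xi=s^{-1}(\mathsf p_1-A_{12}A_{22}^{-1}A_{21}).$$
The matrix $\Xi$ does not depend on $W_{11}$. After the substitution $\tilde W_{11}=W_{11}+\Xi$, the indicator no longer depends on the $y_j$. Derivatives then fall only on $\chi$ and on the Gaussian density. They produce factors bounded by polynomials in $n,r,s^{-1}$ and $\|W\|$, which proves (b).

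By Lemma 3 and orthogonal invariance of $W$, for $0<s<s_0$ we have $\mathbb E\Phi_s(\operatorname{spec}\hat H)=\mathbb P(\zeta_1^s\le x)+O(N^{-D})$. By Lemmas 4 and 5, this equals $\varphi(s)+\tilde O(h^2)$, where
$$\varphi(s)=\mathbb E[R_s;\ \zeta_1\le x].$$
The function $\varphi$ is bounded and holomorphic on $|s|<s_0$. Its $J$-th finite difference at $0$ with step $s_0/r$ is therefore $O(r^{-J})$. Take $J\ge1/\varepsilon$ and
$$\Phi=\sum_{j=1}^J(-1)^{j-1}\binom Jj\Phi_{js_0/r}.\qquad∎$$

## 4. The Gaussian case

We now fix $m$ with $|m|\asymp1$ and regard $b=(b_\alpha)$ as the parameter, with $t_\alpha=b_\alpha/(1-mb_\alpha)\in\mathbb R\cup\{\infty\}$. Call $b$ *admissible* if

- $|b_\alpha|\le C$ for all $\alpha$;
- $a_1=0$ and $a_2\ge c$, where the $a_k$ are given by (2.1);
- $|t_\alpha|\le C$ for all but at most two indices.

Define $E=a_0$, and define $c_G,\sigma,\hat H$ as before. Put
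$$\xi_j=h^{-2}(\lambda_j-E),\qquad q_y=(y-i)^{-1}.$$

Setting the exceptional $t_\alpha$ to zero gives a matrix $H^\circ$. By stability, it has a regular edge within $O(1/N)$ of $E$. By (I2) and rank-two interlacing, w.o.p.
$$\Big|\sum_jq_{\xi_j}-m/h\Big|\le r.\tag{4.1}$$

By the Woodbury formula, $(H-z)^{-1}$ is a.s. continuous in the reciprocals of the exceptional $t_\alpha$. This defines the spectrum when $t_\alpha=\infty$. One eigenvalue is then infinite. The others are those of the remaining matrix compressed to $\mathbf x_\alpha^\perp$, where $\mathbf x_\alpha$ is row $\alpha$ of $X$.

### 4.1 Operators on fields

A *field* is a function $\psi(y;Y)=q_yf(y;Y)$ of a point $y$ and a finite multiset $Y$ on the circle $\mathbb R\cup\{\infty\}$. We require $f$ to be smooth, and unchanged when a point $\infty$ is deleted from $Y$.

For $y'\in Y$, let $\psi^{y'}$ denote $\psi$ with $y$ and $y'$ interchanged. Define
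$$\rho\psi(Y)=f(\infty;Y)=\lim_{y\to\infty}y\psi(y;Y),\qquad \operatorname{tr}\psi(Y)=\sum_{y\in Y}\psi(y;Y\setminus y),$$
$$\mathcal D\psi=-h\Big(2\partial_y\psi+\sum_{y'\in Y}\frac{\psi-\psi^{y'}}{y-y'}\Big),\qquad \mathcal A=\frac{\mathcal D-m}h,\qquad \mathcal M\psi=y\psi-\rho\psi(Y\cup y).$$
For a smooth function $F$ of configurations, put $\nabla F(y;Y)=\partial_yF(Y\cup y)$.

Call $\psi$ *tame* if, for all fixed $j$ and $k$, the derivatives of $f$ of order at most $k$, in angular coordinates on the circle, are

- $O(r^{C_k})$ when $|\sum_{y'\in Y}q_{y'}-m/h|\le r+j$;
- $O(N^{C_k})$ when $|Y|\le N+j$.

Here $C_k$ must be independent of $\varepsilon$. Put $\langle\psi\rangle=\mathbb E\,\rho\psi(\xi_1,\dots,\xi_N)$. By (4.1), $\langle\psi\rangle=\tilde O(1)$ for tame $\psi$.

**Lemma 7.** The operators $\mathcal A$ and $\mathcal M$ preserve tameness. Moreover,
$$\rho\mathcal D=h\operatorname{tr},\qquad\rho\nabla=0,\qquad\mathcal M\mathcal A=\mathcal A\mathcal M+1-2\nabla\rho.\tag{4.2}$$

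*Proof.* From $q_y-q_{y'}=-(y-y')q_yq_{y'}$ we get
$$q_y^{-1}\mathcal A\psi=\Big(\sum_{y'}q_{y'}-\frac mh\Big)f+\sum_{y'}q_{y'}^2\frac{f-f^{y'}}{q_y-q_{y'}}+2q_yf-2\partial_yf,$$
$$q_y^{-1}\mathcal M\psi=if+\frac{f(y;Y\cup\infty)-f(\infty;Y\cup y)}{q_y-q_\infty}.$$
The map $y\mapsto q_y$ embeds the circle smoothly in $\mathbb C$. Each divided difference is therefore smooth. It is controlled by one more derivative of $f$, at configurations in which two points have been moved.

Moving a point changes $\sum q_{y'}$ by $O(1)$. Also $\sum|q_{y'}|^2=\operatorname{Im}\sum q_{y'}$, which is $O(r)$ under the first condition in the definition of tameness. This proves that tameness is preserved.

Setting $y=\infty$ in the first formula gives $\rho\mathcal D=h\operatorname{tr}$. Smoothness at $\infty$ gives $\nabla F=O(y^{-2})$, so $\rho\nabla=0$. Finally, direct computation gives
$$\mathcal D(y\psi)=y\mathcal D\psi-h\psi-h\operatorname{tr}\psi(Y\cup y),\qquad \mathcal D\big(F(Y\cup y)\big)=-2h\nabla F .$$
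Hence $\mathcal D\mathcal M=\mathcal M\mathcal D-h+2h\nabla\rho$, which is the last identity. ∎

Associate with a field the matrix $\psi[H]=\sum_j\psi_ju_ju_j^\top$, where $\psi_j=\psi(\xi_j;\xi\setminus\xi_j)$.

**Lemma 8.** Let $b$ be admissible with $\max|t_\alpha|\le N^{10}$, and let $\psi$ be tame. Then
$$\mathbb E\,\mathbf x_\alpha^\top\psi[H]\mathbf x_\alpha=h^2\Big(\frac{m\langle\psi\rangle}{1+t_\alpha m}+\sum_{k=1}^{99}\frac{(-b_\alpha)^{k-1}h^k\langle\mathcal A^k\psi\rangle}{(1+t_\alpha m)^2}\Big)+\tilde O(h^{100}),\tag{4.3}$$
$$a_2\langle\mathcal A^2\psi\rangle+ha_3\langle\mathcal A^3\psi\rangle=\langle\mathcal M\psi\rangle-\frac hm\langle\psi\rangle+\tilde O(h^2).\tag{4.4}$$

*Proof.* Suppose first that $H$ has simple spectrum, and work in its eigenbasis. The derivative of $\psi[H]$ in a direction $B$ has off-diagonal entries $B_{jk}(\psi_j-\psi_k)/(\lambda_j-\lambda_k)$ and diagonal entries $\sum_kB_{kk}\,\partial\psi_j/\partial\lambda_k$. These stay bounded near degenerate spectra, so $\psi[H]$ is locally Lipschitz.

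We have $\partial H/\partial X_{\alpha i}=t_\alpha(e_i\mathbf x_\alpha^\top+\mathbf x_\alpha e_i^\top)$. Gaussian integration by parts in row $\alpha$ therefore gives
$$\mathbb E\,\mathbf x_\alpha^\top\big((1+t_\alpha\mathcal D)\psi\big)[H]\,\mathbf x_\alpha=N^{-1}\mathbb E\operatorname{tr}\psi(\xi)=h^2\langle\mathcal D\psi\rangle.\tag{4.5}$$
If the spectrum is degenerate, add a small independent GOE matrix to $H$ and let it tend to zero.

Now $1+t_\alpha\mathcal D=(1+t_\alpha m)(1+hb_\alpha\mathcal A)$, and $(1+t_\alpha m)^{-1}=1-mb_\alpha$ is bounded. Applying (4.5) to the tame field $(1+t_\alpha m)^{-1}\sum_{k<100}(-hb_\alpha\mathcal A)^k\psi$ gives (4.3).

The bracket in (4.3) is the Taylor expansion of $w/(1+t_\alpha w)$ about $m$, evaluated at $w=\mathcal D$. Multiply (4.3) by $t_\alpha$ and sum over $\alpha$. Reading $z_0(\mathcal D)$ as a Taylor polynomial in the same way, we get
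$$\mathbb E\operatorname{Tr}H\psi[H]=h^{-1}\langle(\mathcal Dz_0(\mathcal D)+1)\psi\rangle+\tilde O(h^{60}).$$
On the other hand, $\lambda_j=E+h^2\xi_j$ and $\xi_j\psi_j=(\mathcal M\psi)_j+\rho\psi(\xi)$. So the left side equals
$$h^{-1}E\langle\mathcal D\psi\rangle+h\langle\mathcal D\mathcal M\psi\rangle+h^{-1}\langle\psi\rangle .$$
With (4.2), this yields
$$\langle(z_0(\mathcal D)-E)\mathcal D\psi\rangle=h^2\langle\mathcal M\mathcal D\psi\rangle-h^3\langle\psi\rangle+\tilde O(h^{60}).$$
Replace $\psi$ by $m^{-1}(1-h\mathcal A/m)\psi$, whose image under $\mathcal D$ is $\psi-h^2m^{-2}\mathcal A^2\psi$. Dividing by $h^2$ and using $a_1=0$ gives (4.4). ∎

### 4.2 Comparison along a path

**Proposition 9.** Let $b(s)$ be a piecewise smooth admissible path, and let $\Phi$ be as in Lemma 6. Then $\mathbb E\Phi(\operatorname{spec}\hat H)$ is continuous in $s$. Its derivative is

- $\tilde O(h^5\|\dot b\|_1)$ when $\max|t_\alpha|\le N^{10}$;
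- $O(N\|\dot b\|_1)$ whenever all $t_\alpha$ are finite.

*Proof.* Continuity follows from that of the resolvent. Write
$$\Phi(\operatorname{spec}\hat H)=\Phi\big(a_2^{-1/3}(\xi-hc_G)\big)=:\Phi_*(\xi),\qquad\psi=\nabla\Phi_* .$$
The condition $\sum|q_{y'}|^2=O(r)$ allows only $O(r^3)$ points in $[-Cr,Cr]$. So $\psi$ is tame by Lemma 6. It has compact support in $y$, so $\rho\psi=\rho\mathcal M\psi=\rho\mathcal M^2\psi=0$.

Put $p_k=\langle\mathcal A^k\psi\rangle$ and $d=\langle\mathcal A\mathcal M\psi\rangle$. By (4.2),
$$p_1=\mathbb E\sum_j\partial_j\Phi_*,\qquad d=\mathbb E\sum_j\xi_j\partial_j\Phi_*,$$
$$\langle\mathcal M\mathcal A\psi\rangle=d,\qquad\langle\mathcal M\mathcal A^2\psi\rangle=\langle\mathcal A^2\mathcal M\psi\rangle+2p_1 .$$
Applying (4.4) to $\mathcal M\psi$ gives $\langle\mathcal A^2\mathcal M\psi\rangle=\tilde O(h)$. Applying it to $\mathcal A^2\psi$ and to $\mathcal A\psi$ then gives
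$$a_2p_4=2p_1+\tilde O(h),\qquad a_2p_3=d-h\Big(\frac1m+\frac{2a_3}{a_2}\Big)p_1+\tilde O(h^2).\tag{4.6}$$

First differentiate in $s$ with the function $\Phi_*$ held fixed. We have $\dot t_\alpha=(1+t_\alpha m)^2\dot b_\alpha$ and, by (2.1), $\sum_\alpha\dot b_\alpha(-b_\alpha)^{k-1}=N\dot a_{k-1}/k$. So (4.3) gives
$$h^{-2}\Big(\sum_\alpha\dot t_\alpha\,\mathbb E\,\mathbf x_\alpha^\top\psi[H]\mathbf x_\alpha-\dot Ep_1\Big)=\frac{\dot a_2}3p_3+\frac{h\dot a_3}4p_4+\tilde O(h^5\|\dot b\|_1).$$
Here the term $k=1$ cancels $\dot Ep_1$, and the term $k=2$ vanishes because $\dot a_1=0$.

The dependence of $\Phi_*$ on $s$ contributes
$$-h\dot c_Gp_1-\frac{\dot a_2}{3a_2}(d-hc_Gp_1).$$
Add the two contributions, and use (4.6) and $|\dot a_k|\le Ch^3\|\dot b\|_1$. The terms containing $d$ cancel. What remains is
$$hp_1\Big(\frac{\dot a_3}{2a_2}-\frac{a_3\dot a_2}{2a_2^2}-\dot c_G\Big)+\tilde O(h^5\|\dot b\|_1).$$
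The bracket vanishes by the definition of $c_G$. This proves the first bound.

For the second bound, the eigenvalue equation gives
$$\sum_{\alpha\text{ exceptional}}t_\alpha(\mathbf x_\alpha^\top u_j)\mathbf x_\alpha=(\lambda_j-H^\circ)u_j .$$
The reciprocal of the least singular value of two Gaussian rows has bounded moments of any fixed order, for large $N$. Hence, for bounded $\lambda_j$, all the numbers $|(1+t_\alpha m)\mathbf x_\alpha^\top u_j|$ are at most a random variable $Y_0$ with bounded moments. So $|\dot\lambda_j|\le Y_0^2\|\dot b\|_1$, and the derivative is $\tilde O(h^{-2}\|\dot b\|_1)$. ∎

### 4.3 Proof of Theorem 1 for Gaussian $X$

For $4\le N/k\le9$, let $\mathcal W(N,k)$ be the model with $k$ rows and all $b_\alpha=|m|^{-1}\sqrt{N/k}$. Its matrix $T$ is scalar and bounded. Also $a_1=0$ and $a_2\ge|m|^{-3}$, so its edge is regular with uniform constants.

*From $T$ to a scalar matrix.* Append $k=\lfloor N/4\rfloor$ rows with $b_\alpha=0$. Move the nonzero old $b_\alpha$ to $0$ one at a time, in increasing order of their values, with $b_\alpha^2$ decreasing at unit speed. Simultaneously raise the new $b_\alpha$ one at a time to $|m|^{-1}\sqrt{N/k}$, with $b_\alpha^2$ increasing at unit speed.

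This keeps $N^{-1}\sum b_\alpha^2=m^{-2}$, so $a_1=0$ and
$$a_2=N^{-1}\sum_\alpha b_\alpha^2(b_\alpha-1/m).$$
Removing the smallest values first cannot decrease the $b^2$-weighted mean of $b_\alpha-1/m$ over the old rows. Completed new rows have $b_\alpha-1/m\ge1/|m|$. At most two rows are in transit at any time. Thus
$$a_2\ge\min(a_2(0),|m|^{-3})-O(1/N),$$
and the path is admissible.

The $\ell^1$-length of the path is $O(N)$. The times at which some $|t_\alpha|>N^{10}$ have measure $O(N^{-9})$. By Cauchy–Schwarz, they account for length $O(N^{-4})$. By Proposition 9, $\mathbb E\Phi$ changes by $\tilde O(Nh^5)=\tilde O(h^2)$.

Lemma 6, together with Lemma 3(a) for $|x|>r$, now shows that the laws of $\zeta_1$ in the original model and in $\mathcal W(N,\lfloor N/4\rfloor)$ are at Kolmogorov distance $\tilde O(h^2)$.

*From $N$ to $N-1$.* Let $n<N\le2n$ and $k=\lfloor n/4\rfloor$. Use the same $r=n^\varepsilon$ and the same $\Phi$ for all these $N$. Add a row $0$ to $\mathcal W(N,k)$ and follow the path
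$$b_0=s/m,\qquad b_1=\dots=b_k=|m|^{-1}\sqrt{(N-s^2)/k},\qquad0\le s\le1 .$$
It is admissible and has length $O(1)$. The part where $|t_0|>N^{10}$ has length $O(N^{-10})$. So $\mathbb E\Phi$ changes by $\tilde O(h^5)$.

At $s=1$ we have $t_0=\infty$. The compression to $\mathbf x_0^\perp$ is distributed as $(N-1)/N$ times the matrix of $\mathcal W(N-1,k)$. The function $z_0$ is also $(N-1)/N$ times that of $\mathcal W(N-1,k)$. Hence $E$, $c_G/N$ and $\sigma$ all carry this same factor, and the normalized finite spectra have exactly the same law.

Summing over $N\in(n,2n]$ shows that $\mathcal W(n,k)$ and $\mathcal W(2n,k)$ are at Kolmogorov distance $\tilde O(n^{-2/3})$. The first path connects $\mathcal W(2n,k)$ to $\mathcal W(2n,\lfloor 2n/4\rfloor)$ with the same error.

*Telescoping.* Sum these bounds over $n=2^jN$, $j\ge0$. By [FJ, Thm 2.9] and $c_G/(n\sigma)\to0$, the laws for $\mathcal W(n,\lfloor n/4\rfloor)$ converge to $F_1$. Therefore, for Gaussian $X$,
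$$\sup_x|\mathbb P(\zeta_1\le x)-F_1(x)|\lesssim h^2.\tag{4.7}$$

## 5. General entries

A *hybrid* is a matrix with independent entries, where the law of each entry is a mixture of its original law and $N(0,1/N)$. Lemma 3 holds uniformly over hybrids. We write $\mathbb E^G$ for the Gaussian expectation.

Index entries by $e=(\alpha,i)$, viewed as edges of a bipartite graph, and put $\partial_e=\partial/\partial X_e$. Write $e\sim e'$ if $e$ and $e'$ share a row or a column. Let $V_e$ be the symmetric matrix with ones at $(\alpha,i)$ and $(i,\alpha)$, so that $\partial_eG=-GV_eG$.

### 5.1 Derivative bounds

Call $X$ *good* if it satisfies Lemma 3 and $\max|X_e|\le rN^{-1/2}$. A *modification* replaces boundedly many entries by numbers of size at most $rN^{-1/2}$. The bounds in this subsection hold at every modification of a good matrix.

By the resolvent identity, $\|G(\mu+i\sigma)-\Pi\|_{\max}\le Crh$. Taking imaginary parts in (2.2) gives, for every coordinate $A$,
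$$\sum_j\frac{v_j(A)^2}{1+\hat\lambda_j^2}\le \frac{Cr}N.\tag{5.1}$$
So $v_j(A)^2\le Cr^3/N$ when $|\hat\lambda_j|\le2r$. Since $\partial_e\lambda_j=2v_j(\alpha)v_j(i)$, we have, almost everywhere along any coordinate segment,
$$|\partial_e\zeta_1|+|\partial_e\zeta_2|\le Cr^3h.\tag{5.2}$$
By Weyl's inequality, no eigenvalue crosses the gap of Lemma 3(a) under a modification. So a modification moves $\zeta$ by less than $h$.

For $|w|\le Cr$, subtract (2.2) at $\mu+i\sigma$ from (2.2) at $\mu+\sigma w$. Cauchy–Schwarz and (5.1) give
$$\|G(\mu+\sigma w)-\Pi\|_{\max}\le Cr^2h\Big(1+\frac r{\operatorname{dist}(w,\operatorname{spec}\hat H)}\Big).\tag{5.3}$$

Let $v$ be the vector $v_j$ belonging to $\zeta_1$. Let $G^\perp$ be (2.2) at $\mu+\sigma\zeta_1$ with that term omitted. The same computation gives $\|G^\perp-\Pi\|_{\max}\le Cr^3h/\gamma$. Second-order perturbation theory gives $\partial_e\partial_{e'}\zeta_1=-2\sigma^{-1}v^\top V_eG^\perp V_{e'}v$. Hence
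$$|\partial_e\partial_{e'}\zeta_1|\le Cr^3h\,(1_{e\sim e'}+r^3h/\gamma).\tag{5.4}$$

If $u$ is the eigenvector of $\zeta_1$, then (2.4) gives $(TXu)^\top Lu\ge1/2$. So $\|TXu\|\ge c$, and
$$\sum_e(\partial_e\zeta_1)^2=4\sigma^{-2}\|TXu\|^2\ge cN^{4/3}.\tag{5.5}$$
At a multiple eigenvalue, $\partial_e\zeta_1$ here means $2\sigma^{-1}v(\alpha)v(i)$ for a measurable choice of $v$.

Put
$$\ell=r^4h .$$
Fix a smooth $\theta$ that equals $0$ on $(-\infty,-1]$, equals $1$ on $[1,\infty)$, and has $\theta'>0$ in between. For $|y|\le3r$, let
$$Z_y=\sum_j\theta\big((\hat\lambda_j-y)/\ell\big)\,\chi_0(\sigma\hat\lambda_j/\delta).$$
Here $\chi_0$ is smooth, equals $1$ on $(-\infty,\frac12]$, and vanishes on $[1,\infty)$. It simply removes the eigenvalues above the gap.

**Lemma 10.** Let $\Phi=F(Z_{y_1},Z_{y_2},Z_{y_3})$, where $F$ and all its derivatives are bounded. If the edges $e_1,\dots,e_k$ form a graph with $n\ge1$ connected components, then
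$$|\partial_{e_1}\cdots\partial_{e_k}\Phi|\le C_kr^{-n}.$$

*Proof.* The number of components is subadditive under unions of edge sets. By the chain rule, it therefore suffices to treat $Z_y$.

The Helffer–Sjöstrand formula gives $\ell^{-1}\theta'((t-y)/\ell)=\int(t-w)^{-1}d\nu(w)$. The measure $\nu$ is supported in $|w-y|\le2\ell$ and satisfies
$$\int d\nu=0,\qquad \int(\ell/|\operatorname{Im}w|)^k\,d|\nu|\le C_k .$$
For $e_1=(\alpha,i)$ we get $\partial_{e_1}Z_y=2\int G_{\alpha i}(\mu+\sigma w)\,d\nu(w)$.

Further derivatives give products of $k$ entries of $G$, which link the edges in a cyclic order. By (5.3), each factor is $\Pi_{AB}+O(r^{-1}\ell/|\operatorname{Im}w|)$. If $n\ge2$, at least $n$ factors link different components, and these have $\Pi_{AB}=0$. If $n=1$, the product of the constant terms integrates to zero. ∎

### 5.2 Comparison with Gaussian entries

Let $\Phi$ be as in Lemma 10. Let $\mathcal S\subset\mathbb R^2$ be such that $\Phi$ is locally constant at every modification of a good matrix with $\zeta\notin\mathcal S$. Put
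$$Q=N^{-10}+\sup_{\text{hybrids}}\mathbb P(\operatorname{dist}(\zeta,\mathcal S)\le h).$$

**Lemma 11.** Consider a hybrid whose normalized entries have fourth cumulants $\kappa_e$, and let $\mathcal K=\frac1{24N^2}\sum_e\kappa_e\partial_e^4$. For every fixed $J\ge1$,
$$\mathbb E\Phi=\sum_{k<J}\frac1{k!}\mathbb E^G\mathcal K^k\Phi+O(r^{-J}Q)+\tilde O(N^{-1/2}Q).$$

*Proof.* Let $\varphi=\mathcal K^k\Phi$. By Lemma 10, any derivative of $\varphi$ of fixed positive order, maximized over modifications, has expected absolute value $O(Q)$ under every hybrid.

Under $\mathbb E_s$, let each entry independently have the given law with probability $s$, and the Gaussian law otherwise. Then $\frac d{ds}\mathbb E_s\varphi$ is the sum over $e$ of the effect of changing the law of $X_e$. Taylor expansion about $X_e=0$, with a fifth-order remainder, gives
$$\frac d{ds}\mathbb E_s\varphi=\frac16\sum_e\mathbb E[X_e^3]\;\mathbb E_s\big[\partial_e^3\varphi|_{X_e=0}\big]+\mathbb E_s\mathcal K\varphi+\tilde O(N^{-1/2}Q).$$
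Restoring $X_e$ in the fourth-order term has been absorbed in the error.

The function $\varphi$ is invariant under changing the sign of any row or column of $X$. So $\partial_e^3\varphi|_{X_e=0}$ is odd in the rest of row $\alpha$, and also odd in the rest of column $i$. Its expectation vanishes if either of these is made Gaussian. The expectation therefore equals the double difference obtained by replacing both with Gaussians.

Telescope both replacements entry by entry. This gives $O(N^2)$ double differences. Each is $\tilde O(N^{-3}Q)$, because two moments match in each of the two entries involved. So the third-order terms total
$$\tilde O(N^2\cdot N^{-3/2}\cdot N^{-1}Q)=\tilde O(N^{-1/2}Q).$$

We have shown that $\mathbb E_s\varphi=\mathbb E^G\varphi+\int_0^s\mathbb E_{s'}\mathcal K\varphi\,ds'+\tilde O(N^{-1/2}Q)$. Iterate this $J$ times. All but a fraction $O(1/N)$ of the $J$-tuples of edges have $J$ components. So Lemma 10 gives $|\mathbb E_s\mathcal K^J\Phi|\le C(r^{-J}+N^{-1})Q$, which completes the proof. ∎

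**Lemma 12.** For every hybrid, every $x$, and all $a,u\ge h$,
$$\mathbb P(|\zeta_1-x|\le a,\ \gamma\le u)\lesssim au,\qquad\mathbb P(|\zeta_1-x|\le a)\lesssim a .$$

*Proof.* Let $q_*$ be the supremum of $u^{-1}\mathbb P(|\zeta_1-y|\le\ell,\ \zeta_2\ge y-u)$ over hybrids, $y\in\mathbb R$ and $u\ge\ell$. By a covering argument, it suffices to show $q_*\lesssim\ell$. By Lemma 3(a), we may assume $y$ and $y-u$ lie in $[-2r,2r]$.

Let $\chi$ be smooth and nondecreasing, equal to $0$ below $1/3$ and to $1$ above $2/3$. Take
$$\Phi=[\chi(Z_{y-2\ell})-\chi(Z_{y+2\ell})]\;\chi(Z_{y-u-\ell}-1).$$
On modifications of good matrices, $0\le\Phi\le1$, and $\Phi=1$ on the event in question. Moreover, $\Phi$ vanishes unless $|\zeta_1-y|\le3\ell$ and $\zeta_2\ge y-u-2\ell$.

Hence $Q\le Cuq_*+N^{-10}$, and $\mathbb E^G\Phi\lesssim\ell u$ by Lemma 5. Lemma 11 with $J=1$ gives $q_*\le\tilde O(\ell)+o(1)\,q_*$. ∎

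### 5.3 Removing the smoothing error

Fix $J\ge1/\varepsilon$. Choose a smooth $\phi$, equal to $1$ on $(-\infty,-\frac12]$ and to $0$ on $[\frac12,\infty)$, such that $\omega=\phi-1_{(-\infty,0]}$ satisfies
$$\int t^k\omega(t)\,dt=0\qquad(0\le k<J).$$
This is arranged by adding a polynomial times a bump function to any smooth step.

**Lemma 13.** For every hybrid and every $x$, $\ \mathbb E\,\omega((\zeta_1-x)/\ell)=\tilde O(h^2)$.

*Proof.* We show that a sparse set of entries gives $\zeta_1$ a nearly Gaussian conditional fluctuation, of size much larger than $\ell$.

Let $S$ contain each entry independently with probability $r^{10}/N$, independently of $X$. By Chernoff's bound, (5.2) and (5.5), w.o.p. every row and column meets $S$ in at most $Cr^{10}$ entries, and
$$\sum_{e\in S}(\partial_e\zeta_1)^2\ge cr^{10}N^{1/3}.\tag{5.6}$$

Let $\mathcal F$ be generated by $S$ and the entries outside $S$. In this proof, $\|\cdot\|_p$ denotes the $L^p$ norm conditional on $\mathcal F$. By Markov's inequality, an event that holds w.o.p. also holds conditionally w.o.p., outside a negligible set in $\mathcal F$.

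Put $D_ef=f-\mathbb E_ef$, where $\mathbb E_e$ integrates out $X_e$. The Burkholder and Minkowski inequalities give, for $p\ge2$,
$$\|f-\mathbb E[f|\mathcal F]\|_p\le C_p\Big(\sum_{e\in S}\|D_ef\|_p^2\Big)^{1/2}.\tag{5.7}$$
Let $\bar\zeta_j=\mathbb E[\zeta_j|\mathcal F]$ and $\bar\gamma=\bar\zeta_1-\bar\zeta_2$. By (5.2), $\|D_e\zeta_j\|_p\le Cr^4hN^{-1/2}$. So (5.7) gives, w.o.p.,
$$|\zeta_j-\bar\zeta_j|\le r^{10}h\qquad(j=1,2).\tag{5.8}$$

Suppose that $\beta:=h/\bar\gamma\le r^{-20}$. Then w.o.p. $\gamma\ge\bar\gamma/2$ at all modifications. Also $\beta\ge N^{-1/2}$, because $\bar\gamma\le3r$. Decompose
$$\zeta_1=\bar\zeta_1+\sum_{e\in S}f_e+R,\qquad f_e=\mathbb E[D_e\zeta_1\mid\mathcal F,X_e].$$
Given $\mathcal F$, the $f_e$ are independent and centered.

By (5.4), for $e'\neq e$,
$$\|D_{e'}D_e\zeta_1\|_p\le Cr^5hN^{-1}(1_{e\sim e'}+r^3\beta).$$
We have $D_eR=D_e\zeta_1-f_e$. Apply (5.7) first to $D_e\zeta_1$ with $X_e$ fixed, and then to $R$. This gives
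$$\|D_eR\|_p\le Cr^{13}\beta hN^{-1/2},\qquad\|R\|_p\le Cr^{18}\beta h.\tag{5.9}$$

By (5.4) again, w.o.p. $D_e\zeta_1=X_e\,\partial_e\zeta_1|_{X_e=0}+O(r^5h/N)$. Together with (5.9), this gives
$$\|f_e\|_2=N^{-1/2}\|\partial_e\zeta_1\|_2+O(r^{13}\beta hN^{-1/2}).$$
By (5.6), the conditional standard deviation $\varsigma$ of $\sum f_e$ therefore satisfies $\varsigma\ge cr^5h=cr\ell$. Moreover, $\varsigma^{-3}\sum\|f_e\|_3^3\lesssim N^{-1/2}$.

By the Berry–Esseen theorem and (5.9), the conditional law of $\zeta_1$ is within Kolmogorov distance $\tilde O(\beta)$ of $N(\bar\zeta_1,\varsigma^2)$. The function $\omega((\cdot-x)/\ell)$ has bounded variation. By the vanishing moments, its integral against this normal law is $O((\ell/\varsigma)^J)=O(N^{-1})$.

Combining this with (5.8), and using the trivial bound when $\beta>r^{-20}$, we obtain w.o.p.
$$\big|\mathbb E[\omega((\zeta_1-x)/\ell)\mid\mathcal F]\big|\lesssim\min(1,h/\bar\gamma)\,1\{|\bar\zeta_1-x|\le2r^{10}h\}+N^{-D}.$$
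By Lemma 12 and (5.8), $\mathbb P(|\bar\zeta_1-x|\le2r^{10}h,\ \bar\gamma\le u)\lesssim hu$ for $u\ge h$. So each of the $O(\log N)$ dyadic ranges of $\bar\gamma$ contributes $\tilde O(h^2)$. ∎

### 5.4 Proof of Theorem 1

By Lemma 3(a) and the tails of $F_1$, we may assume $|x|\le r$.

Let $F=\phi\circ\theta^{-1}$ on $(0,1)$, extended by constants, and put $\Phi=F(Z_x)$. The function $F$ is smooth. On good matrices, $\Phi=\phi((\zeta_1-x)/\ell)$ unless both $\zeta_1$ and $\zeta_2$ lie in $[x-\ell,x+\ell]$. By Lemmas 12 and 13, for every hybrid,
$$\mathbb P(\zeta_1\le x)=\mathbb E\Phi+\tilde O(h^2).\tag{5.10}$$

In Lemma 11 we may take $\mathcal S=\{|\zeta_1-x|\le\ell\}$, so that $Q\lesssim h$. Hence
$$\mathbb P(\zeta_1\le x)=\sum_{k<J}\frac1{k!}\mathbb E^G\mathcal K^k\Phi+\tilde O(h^2).\tag{5.11}$$
The term $k=0$ is $F_1(x)+\tilde O(h^2)$, by (5.10) and (4.7). We evaluate the other terms by differentiating (4.7) with respect to $T$.

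*Reduction to derivatives in $T$.* Take edges $e_j=(\alpha_j,i_j)$, $1\le j\le k$, in distinct rows and columns. The other tuples contribute $O(1/N)$ to $\mathbb E^G\mathcal K^k\Phi$.

Let $\mathsf U(s_1,\dots,s_k)$ be the Gaussian expectation of $\Phi$ when the entries of row $\alpha_j$ have variance $s_j/N$, with $|s_j-1|\le c$. This is equivalent to replacing $t_{\alpha_j}$ by $s_jt_{\alpha_j}$. By stability, the edge stays regular and moves by $O(1/N)$. Lemmas 3 and 5, and hence §§5.1–5.3, remain valid for this model with the original $\mu$ and $\sigma$.

By the heat equation, $\partial_{s_j}$ acts inside the expectation as $(2N)^{-1}\sum_i\partial_{\alpha_ji}^2$. By Lemma 10, every fixed derivative of $\mathsf U$ is therefore $O(1)$.

If $\varphi$ is invariant under rotations of columns $i$ and $i'$, then $\mathbb E^G(p\,\partial_{\alpha i}+q\,\partial_{\alpha i'})^4\varphi$ is a multiple of $(p^2+q^2)^2$. Thus
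$$\mathbb E^G\partial_{\alpha i}^4\varphi=3\,\mathbb E^G\partial_{\alpha i}^2\partial_{\alpha i'}^2\varphi .$$
Apply this to each $e_j$ with a fresh column $i_j'$, and average over all choices of $2k$ distinct columns. This gives
$$\mathbb E^G\partial_{e_1}^4\cdots\partial_{e_k}^4\Phi=12^k\,\partial_{s_1}^2\cdots\partial_{s_k}^2\mathsf U(1,\dots,1)+O(1/N).\tag{5.12}$$

*Evaluation.* In the perturbed model, $c_G$ and $a_2$ change by $O(1/N)$, and $E$ changes according to (2.3). Since $F_1'$ and $F_1''$ are bounded, (5.10) and (4.7) give
$$\mathsf U(s)=F_1(x)-\frac{F_1'(x)}{N\sigma}\sum_{j=1}^k\Big(\frac{s_jt_{\alpha_j}}{1+s_jt_{\alpha_j}m}-b_{\alpha_j}\Big)+\mathsf R(s),\qquad\|\mathsf R\|_{C^0}\lesssim h^2 .$$
Every fixed derivative of $\mathsf R$ is $O(1)$. The interpolation inequality
$$\|\mathsf R\|_{C^{2k}}\le C\|\mathsf R\|_{C^0}^{1-2k/n}\|\mathsf R\|_{C^n}^{2k/n},\qquad n\ge 2k/\varepsilon,$$
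then gives $\|\mathsf R\|_{C^{2k}}\lesssim h^2$.

For $k\ge2$, the mixed derivatives of the explicit part vanish, so $\mathbb E^G\mathcal K^k\Phi=\tilde O(h^2)$. For $k=1$, (5.12) gives
$$\mathbb E^G\mathcal K\Phi=\frac{F_1'(x)}{N\sigma}\cdot\frac{12}{24N^2}\sum_{\alpha,i}\kappa_{\alpha i}\frac{2mt_\alpha^2}{(1+t_\alpha m)^3}+\tilde O(h^2)=-\frac{c_\kappa}{N\sigma}F_1'(x)+\tilde O(h^2).$$

Since $c_\kappa/(N\sigma)=O(h)$, equation (5.11) becomes
$$\mathbb P(\zeta_1\le x)=F_1\Big(x-\frac{c_\kappa}{N\sigma}\Big)+\tilde O(h^2),$$
uniformly in $x$. W.o.p. $\zeta_1=(\lambda-E-c_G/N)/\sigma$. As $\varepsilon$ is arbitrary, Theorem 1 follows. ∎

## References

[BH] P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.

[Ch] S. Chatterjee, *Fluctuations of eigenvalues and second order Poincaré inequalities*, Probab. Theory Related Fields 143 (2009).

[CL] G. Chen, X. Lyu, *Tracy–Widom law for sample covariance matrices under quadratic form concentration*, arXiv:2610.41416.

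[DY] X. Ding, F. Yang, *A necessary and sufficient condition for edge universality at the largest singular values of covariance matrices*, arXiv:1607.06873.

[FJ] Z. Fan, I. M. Johnstone, *Tracy–Widom at each edge of real covariance and MANOVA estimators*, arXiv:1707.02352.

[Ha] L. R. Haff, *An identity for the Wishart distribution with applications*, J. Multivariate Anal. 9 (1979).

[HLS] J. Y. Hwang, J. O. Lee, K. Schnelli, *Local law and Tracy–Widom limit for sparse sample covariance matrices*, Ann. Appl. Probab. 29 (2019).

[KX] D. Keating, J. Xu, *Airy limit for β-additions through Dunkl operators*, arXiv:2411.12149.

[KY] A. Knowles, J. Yin, *Anisotropic local laws for random matrices*, Probab. Theory Related Fields 169 (2017).

[LS] J. O. Lee, K. Schnelli, *Tracy–Widom distribution for the largest eigenvalue of real sample covariance matrices with general population*, arXiv:1409.4979.

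[Ma] Z. Ma, *Accuracy of the Tracy–Widom limits for the extreme eigenvalues in white Wishart matrices*, Bernoulli 18 (2012), 322–359.

[Mi] N. Minami, *Local fluctuation of the spectrum of a multidimensional Anderson tight binding model*, Comm. Math. Phys. 177 (1996).

[Ra] R. Ramer, *On nonlinear transformations of Gaussian measures*, J. Funct. Anal. 15 (1974).

[SX] K. Schnelli, Y. Xu, *Convergence rate to the Tracy–Widom laws for the largest eigenvalue of sample covariance matrices*, arXiv:2108.02728.

[Wa] H. Wang, *Quantitative universality for the largest eigenvalue of sample covariance matrices*, arXiv:1912.05473.
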